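\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
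\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Flexibility of simple Lyapunov spectra in every isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bochi, Katok and Rodriguez Hertz conjectured that every list of numbers with zero sum is the Lyapunov spectrum of an ergodic $C^\infty$ conservative diffeomorphism, in any prescribed isotopy class. We prove this for all lists without repetitions, on every closed connected manifold of dimension at least six. In particular every isotopy class of such a manifold contains an ergodic $C^\infty$ conservative diffeomorphism with nonzero exponents. On tori of these dimensions this answers, for simple spectra, a question of Carrasco and Saghin.

No invariant cone field is used. We show by Cerf theory that every isotopy class contains a diffeomorphism with a first integral that is regular almost everywhere. From it we produce a diffeomorphism whose first return map to a cube is a skew product over an expanding map. The ergodicity and the exponents of this skew product can be adjusted by changes that are small in the $C^\infty$ topology.
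\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$ with a smooth volume $\mu$, and let $\Diff^\infty_\mu(M)$ be the group of $C^\infty$ diffeomorphisms that preserve $\mu$. An ergodic element $f$ of this group has $d$ \emph{Lyapunov exponents}
\[
\chi_1(f)\ge\dots\ge\chi_d(f),
\]
the exponential growth rates of the singular values of $D_xf^n$ at almost every point. Their sum is zero. The flexibility program of Bochi, Katok and Rodriguez Hertz predicts that there is no other restriction, even when the topological type of $f$ is prescribed.

\begin{conjecture}[Strong flexibility, {\cite[Conjecture 1.2]{BKRH}}]
For every connected component of $\Diff^\infty_\mu(M)$ and all numbers $\xi_1\ge\dots\ge\xi_d$ with zero sum, the component contains an ergodic $f$ with $\chi_i(f)=\xi_i$ for all $i$.
\end{conjecture}

For homotopy classes on $\T^d$ and nonzero $\xi_i$ this is Question 2 of Carrasco and Saghin \cite{CS}.

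\paragraph{Known constructions} Smooth ergodic diffeomorphisms exist on every closed manifold \cite{AK,An,Ka,BFK}, and in dimension at least two they can be chosen with nonzero exponents \cite{Ka,DP}. These examples are homotopic to the identity. In other classes the usual starting point is a hyperbolic model, such as a pseudo-Anosov map \cite{GK} or a toral automorphism. For a hyperbolic automorphism with simple spectrum, \cite{BKRH} realizes every simple spectrum of the same index that is strictly majorized by the linear one. In \cite{CS} the authors go beyond majorization, for large powers of automorphisms of $\T^3$ and $\T^4$.

A general isotopy class has no such model, and already the existence of one ergodic element is a problem. Ergodicity is generic in the $C^1$ topology \cite{GE}, but in the $C^\infty$ topology invariant tori of codimension one exclude it on open sets \cite{Yo}. We know of no earlier construction of ergodic elements of $\Diff_\mu^\infty(M)$ that applies to arbitrary isotopy classes of high dimensional manifolds.

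\subsection{Flexibility in an isotopy class}

Our main result proves the conjecture for simple spectra in dimension at least six. There is no hypothesis on the topology of $M$ or on the class.

\begin{theoremA}
Let $M$ be a closed connected manifold of dimension $d\ge6$, and let $\xi_1>\dots>\xi_d$ have zero sum. Every connected component of $\Diff^\infty_\mu(M)$ contains an ergodic diffeomorphism $f$ with $\chi_i(f)=\xi_i$ for all $i$.
\end{theoremA}

Thus every isotopy class contains smooth ergodic conservative diffeomorphisms with nonzero exponents, of any unstable index and, by Pesin's formula, of any positive metric entropy. On $\T^d$, $d\geq 6$, every simple spectrum occurs in the homotopy class of every $L\in \mathrm{GL}(d,\Z)$.

\begin{remark}
The proof allows one repetition in the list, see Appendix A. We do not obtain general spectra with multiplicities, and in particular not the zero spectrum. Dimensions below six and manifolds with boundary are not treated.
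\end{remark}

The hyperbolic model is replaced by the following topological result.

\begin{theoremB}
Let $M$ be a closed connected manifold of dimension $d\ge6$. Every diffeomorphism of $M$ is isotopic to a $C^\infty$ diffeomorphism $h$ that preserves a smooth volume and has the following properties.
\begin{enumerate}
\item There are finitely many disjoint invariant open sets $U$, the \emph{pieces}, whose union has full measure. Each carries a proper submersion $\rho:U\to(0,1)$ with connected fibers such that $\rho\circ h=\rho$.
\item There is an embedded tube $\D\times[\sigma_-,\sigma_+]$, with $\D$ the unit ball of $\R^{d-1}$, on which the volume is $dx\,d\sigma$ and $h(x,\sigma)=(\iota x,\sigma)$. Here $\iota\ne\id$ is an orthogonal involution.
\item Finitely many values $\sigma_0<\dots<\sigma_p$ in $(\sigma_-,\sigma_+)$ cut the tube into parts, each contained in a piece, on which $\rho$ depends only on $\sigma$. On each \emph{segment} $\D\times(\sigma_{l-1},\sigma_l)$ the function $\rho$ takes all values in $(0,1)$, and every piece contains a segment.
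\end{enumerate}
\end{theoremB}

\subsection{Ideas of the proofs}

We have no information on the dynamics of $h$ inside the levels of $\rho$, and we never need any. We compose $h$ with a slow flow that moves upwards across the levels and returns down through the tube. By recurrence almost every orbit must use the return path. The flow destroys the first integral $\rho$. However, if the return path is made to rotate, a circle-valued first integral survives, whose levels are helicoids.

Inside the tube the dynamics is given by a flow, which we can cut and reconnect at will. We use this to multiply the surviving integral by a large integer $K$ at each passage. The first return map to a cube then becomes a skew product over $s\mapsto Ks \bmod 1$. This exact factor is what excludes invariant tori: almost every orbit visits every slice $\{s\in J\}$, however thin.

A thin slice carries little flux, so it can be sent through a complicated device at a small cost in the $C^\infty$ topology. We use a nested sequence of slices to improve ergodicity and to correct the exponents. A fixed random perturbation prevents cancellation between long products of derivatives, so that the corrections add up.

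Several ingredients have a history. That noise makes singular values almost multiplicative is used for linear cocycles in \cite{LY,FGQ,AFGQ}. Random conservative perturbations supported in small balls of many sizes appear in \cite{GE}. Flows that vanish to infinite order on a singular set go back to \cite{An,Ka}, and piecewise affine maps are realized by conservative flows in \cite{CMPP}. The stabilization argument behind Theorem B is modeled on the Reidemeister--Singer theorem, as proved in \cite{La}.

\subsection*{Organization of the article}
Section 2 fixes notation and states the results that we quote. Section 3 contains the abstract results on skew products. In Section 4 we deform the map of Theorem B into one whose return map is a skew product. Theorem A is proved in Section 5. Theorem B is proved in Section 6, which is independent of Sections 3--5.

\section{Preliminaries}

\subsection{Volumes}

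A volume is a smooth positive density. On a compact connected manifold a function of zero mean is a divergence, and two volumes of equal mass differ by a diffeomorphism isotopic to the identity \cite{Mo}. Both facts hold with parameters, and with supports in a given connected open set. It follows that isotopic elements of $\Diff^\infty_\mu(M)$ lie in the same component. So for Theorem A it suffices to find, in the given isotopy class, a diffeomorphism that has the required properties for \emph{some} invariant volume.

\subsection{Skew products and Lyapunov exponents}

Let $I=[0,1]$, $F=I^{d-1}$ and $\Omega=I\times F$, with points $(s,z)$ and Lebesgue measure $|\cdot|$. Fix an integer $K\geq2$ and let $Bs=Ks\bmod1$. For $A\in\mathrm{GL}(d-1,\R)$ put
\[
|A|_*=\log\max(\|A\|,\|A^{-1}\|),\qquad \kappa(A)=\big(\log\|\wedge^jA\|\big)_{j=1}^{d-2}\in\R^{d-2}.
\]
Inequalities between vectors are coordinatewise. We have
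\begin{equation}\label{eq.kappa}
\kappa(A_2A_1)\le\kappa(A_2)+\kappa(A_1),\qquad |\kappa(A_2AA_1)-\kappa(A)|\le C(|A_1|_*+|A_2|_*).
\end{equation}

\begin{definition}
A \emph{skew product} is a measure preserving bijection of $\Omega$, modulo null sets, of the form $\Phi(s,z)=(Bs,\Phi_s(z))$, which is smooth near almost every point and has $|D_z\Phi|_*\in L^1$. A \emph{fibered map} is defined in the same way, with the identity in place of $B$.
\end{definition}

A skew product has $|\det D_z\Phi|=1/K$. Its Lyapunov exponents are $\log K$ and the $d-1$ exponents of the cocycle $D_z\Phi$. The integrated partial sums of the latter form the vector
\[
\Lambda(\Phi)=\lim_{n\to\infty}\frac1n\int_\Omega\kappa(D_z\Phi^n).
\]
We also set $\Lambda_0=0$ and $\Lambda_{d-1}=-\log K$. For $S\subset I$ of positive measure let $r_S$ be the first return time of $B$ to $S$, and put
\[
b(\Phi,S)=\int_{S\times F}\kappa(D_z\Phi^{r_S}).
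\]
Since $B$ is ergodic, subadditivity gives
\begin{equation}\label{eq.mono}
\Lambda(\Phi)\le b(\Phi,S)\le b(\Phi,S')\qquad\text{for }S\subset S'.
\end{equation}
We will use the following elementary bound. If a function $0<\delta\le1$ on a set $A$ of measure at most one satisfies $|\{\delta<\eta\}|\le L\eta^c$ for all $\eta>0$, with $L\ge1$, then
\begin{equation}\label{eq.log}
\int_A\log^2\delta\le C_c\,|A|\,\big(1+\log^2(L/|A|)\big).
\end{equation}

\subsection{Paths of Morse functions}\label{sec.cerf}

Call a Morse function on $M$ \emph{good} if it has one local minimum, one local maximum, and critical points of larger index have larger values. We use the following results of Cerf \cite{Ce}. For the first three see also \cite[Theorem 1.6, Lemma 2.5 and \S1.5]{La}.
\begin{enumerate}
\item[(C1)] Two good functions are joined by a path of functions that are good except at finitely many births and deaths of pairs of critical points of indices $(k,k+1)$, $1\le k\le d-2$.
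\item[(C2)] A birth can be transported along any path of Morse functions, and births of the same index in a connected level are unique up to homotopy. Hence the birth of a pair $(k,k+1)$ is a well defined operation on the path components of the space of good functions. These operations commute with each other and with diffeomorphisms.
\item[(C3)] Along a generic path of Morse functions and gradient-like fields, an orbit joins two critical points of the same index only at finitely many times, the \emph{slides}. At a slide there is one such orbit, and the tangent spaces of the two invariant manifolds meet only in its direction.
\item[(C4)] For $d\ge6$ the group of orientation preserving diffeomorphisms of the closed $d$-ball is connected.
\end{enumerate}

\section{Controlling the exponents and the ergodicity of skew products}

\subsection{A random perturbation}

Let $\mathfrak a$ be the space of divergence free affine vector fields on $\R^{d-1}$. For each $k\ge k_0$ take the grid of mesh $2^{-k}$ in $\R^d$ together with its shifts by half steps, $2^d$ grids in all. Keep the cubes $Q\subset\Omega$ at distance at least $2^{-k}$ from $\partial\Omega$. We write $\lambda Q$ for the concentric cube with ratio $\lambda$.

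For $w$ in the unit ball of $\mathfrak a$, cutting off a primitive gives a divergence free field $v_{Q,w}$ tangent to the fibers $\{s\}\times F$. It is supported in $Q$, equals $w$ on $0.9Q$, and has $C^r$ norm at most $C_r2^{kr}$. Let $\omega=(\omega_Q)$ be independent and uniformly distributed in the unit ball of $\mathfrak a$. Each grid of mesh $2^{-k}$ defines a \emph{layer}, the time-one map of $2^{-k^2}\sum_Qv_{Q,\omega_Q}$. Let $G_\omega$ be the composition of all the layers, the coarser ones acting first.

The composition converges in $C^\infty$. We fix $k_0=k_0(d)$ so large that every composition of layers is $2$-bi-Lipschitz, and that the layers of mesh $2^{-k}$ together move points by less than $2^{-k}/100$.

\begin{theorem}\label{teo.noise}
There is $C=C(d)$ with the following property. If $\Psi$ is a skew product that does not depend on $\omega$ and $\Phi=\Psi\circ G_\omega$, then for every $S$
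\[
\E\,|b(\Phi,S)-\Lambda(\Phi)|\le C|S|\,(1+\log^2|S|).
\]
\end{theorem}

\begin{proof}
Fix $j$. Let $r_n$ be the $n$-th return time to $S$ and $c_n=\E\int_{S\times F}\log\|\wedge^jD_z\Phi^{r_n}\|$. Then $c_1=\E\, b_j(\Phi,S)$, and $c_n/n$ decreases to $\E\Lambda_j(\Phi)$ along the powers of two. It is therefore enough to prove
\begin{equation}\label{eq.doubling}
2c_n-c_{2n}\le C|S|\big(1+\log^2(n/|S|)\big).
\end{equation}
The left side is the expected integral over $x=(s,z)\in S\times F$ of
\[
\Delta=\log\frac{\|A_2\|\,\|A_1\|}{\|A_2A_1\|},\qquad A_1=\wedge^jD_z\Phi^{r_n}(x),\quad A_2=\wedge^jD_z\Phi^{r_{2n}-r_n}(x'),\quad x'=\Phi^{r_n}x .
\]
Fix $x$, and let $\delta(s)$ be the distance from $B^{r_n}s$ to the other points $B^is$, $0\le i<r_{2n}$. Call a cube \emph{private} if its side is less than $\delta(s)$ and its projection to $I$ contains $B^{r_n}s$. The variables of the private cubes act on this orbit segment only at time $r_n$. Condition on all the other variables. This determines $x'$.

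Let $k\ge k_0$ be minimal with $2^{-k}<\min(\delta(s),\dist(x',\partial\Omega)/10d)$. Follow $x'$ through the layers. For at least one layer of mesh $2^{-k}$, the incoming point lies in $0.8Q$ for a cube $Q$ of that layer. Take the first such layer. This choice depends only on earlier layers, so we may condition on everything except $\omega_Q$, which remains uniform. Near the incoming point the layer is the affine map $\exp(2^{-k^2}\omega_Q)$. Let $y$ be the image point and $L$ the linear part. The pair $(y,L)$ lies in a fixed compact subset of $\R^{d-1}\times\mathrm{SL}(d-1,\R)$ and has density at most $2^{Ck^2}$.

Since $Q$ is private, $A_2A_1=A'(y)\,(\wedge^jL)\,A''$, where $A''$ is fixed and $A'$ depends on $\omega_Q$ only through $y$. Moreover $\|A_1\|\le C\|A''\|$ and $\|A_2\|\le C\|A'\|$. Using the top singular vectors of $A'$ and $A''$ we get unit vectors $e'(y)$ and $e''$ with
\[
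\Delta\le C-\log|\langle e'(y),(\wedge^jL)e''\rangle|.
\]
The representation $\wedge^j$ of $\mathrm{SL}(d-1,\R)$ is irreducible. So, as $e',e''$ range over unit vectors, the functions $L\mapsto\langle e',(\wedge^jL)e''\rangle$ form a compact family of nonzero polynomials on this group. By the Remez inequality, the subset of our compact set where one of them has modulus less than $\eta$ has measure at most $C\eta^c$. Hence the conditional expectation of $\Delta$ is at most
\[
Ck^2\le C\big(1+\log^2\delta(s)+\log^2\dist(x',\partial\Omega)\big).
\]

It remains to integrate in $x$. For each $\omega$ the point $x'$ is uniformly distributed in $S\times F$, so \eqref{eq.log} applies to the last term. By Kac's formula $|\{s\in S:r_{2n}>T\}|\le 2n/T$. Also $|\{|B^is-B^{i'}s|<\eta\}|\le2\eta$ for $i\ne i'$. Taking $T=\eta^{-1/3}$ gives $|\{\delta<\eta\}|\le Cn\eta^{1/3}$, and \eqref{eq.log} yields \eqref{eq.doubling}.
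\end{proof}

Let $J_\ell=[1/K,\,1/K+K^{-\ell})$. This is the set of numbers whose expansion in base $K$ starts with the word $10\dots0$ of length $\ell$.

\begin{corollary}\label{cor.add}
Let $R$ be a skew product and $\Gamma,H,H_\ell$ fibered maps, none depending on $\omega$. Assume that, as $\ell\to\infty$,
\begin{enumerate}
\item $H_\ell\to H$ in $C^1$ near almost every point, and the restrictions of $|D_zH_\ell|_*$ to $(I\setminus J_\ell)\times F$ are uniformly integrable;
\item $\int_{J_\ell\times F}\kappa(D_zH_\ell)\to w$.
\end{enumerate}
Put $\Phi=RH\Gamma G_\omega$ and $\Phi_\ell=RH_\ell\Gamma G_\omega$. Then $\limsup b(\Phi_\ell,S)\le b(\Phi,S)+w$ for all $\omega$ and $S$, and $\Lambda(\Phi_\ell)\to\Lambda(\Phi)+w$ in probability.
\end{corollary}

\begin{proof}
Let $S_\ell=S\cup J_\ell\cup BJ_\ell$. We claim that $b(\Phi_\ell,S_\ell)\to b(\Phi,S)+w$ for every $\omega$. The returns to $S_\ell$ that start in $J_\ell$ have length one, and by \eqref{eq.kappa} their contribution tends to $w$. The other returns do not use $H_\ell$ over $J_\ell$. Among them, consider the returns from $S$ to $S$ of length at most $n$ that avoid $J_\ell\cup BJ_\ell$. By the first hypothesis their contribution tends to the part of $b(\Phi,S)$ where $r_S\le n$. The remaining orbit segments cover a set of measure at most $\int_{\{r_S>n\}}r_S+o(1)$. By uniform integrability their contribution is small when $n$ is large. This proves the claim.

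The first assertion now follows from \eqref{eq.mono}. For the second, apply Theorem \ref{teo.noise} to $(\Phi_\ell,S_\ell)$ and to $(\Phi,S)$, and let $|S|\to0$.
\end{proof}

\subsection{Random translations on a thin slice}

For a bounded function $\varphi$ on $\Omega$ we denote by $\varphi^*_\Phi$ the limit of its Birkhoff averages under $\Phi$.

\begin{proposition}\label{pro.erg}
Divide $J=J_\ell$ into $N=K^p$ equal intervals, where $1\le p\le\ell$. Let $T$ be a random fibered map which is the identity outside $J\times F$, and let $T_i$ be its restriction over the $i$-th interval. Assume that any $N-1$ of the $T_i$ are independent, and that $T_i(s,z)$ is uniformly distributed in $\{s\}\times F$ for almost every $(s,z)$. Let $\Phi=RTH$, with $R$ a fixed skew product and $H$ a fixed fibered map. If $|\varphi|\le1$ and $\int\varphi=0$, then $\E\|\varphi^*_\Phi\|_1\le CN^{-1/6}$, with $C$ absolute.
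\end{proposition}

\begin{proof}
Let $s_0,s_1,\dots$ be the successive visits to $J$ of a uniformly chosen $s_0\in J$, and write $r=r_J$. The word defining $J$ does not overlap itself. So the strings of digits between the ends of consecutive occurrences are independent, and have length at least $\ell$. Hence the subintervals containing $s_0,s_1,\dots$ are independent and uniform. Also $r$ is the waiting time for this word, so $\mathbb P(r>a+a')\le \mathbb P(r>a)\,\mathbb P(r>a')$. Its mean is $1/|J|$, and therefore $\int_Jr^2\le C/|J|$.

For an orbit that starts in $J\times F$, let $(s_i,z_i)$ be the position just after $T$ acts at the $i$-th visit. The sum of $\varphi$ over the next $r(s_i)$ iterates is $\phi(s_i,z_i)$, for a function $\phi$ that does not depend on $T$ and satisfies $|\phi|\le r$. Put $\bar\phi(s)=\int_F\phi(s,z)\,dz$. By Kac's formula $\int_J\bar\phi=\int\varphi=0$, so the averages of $\bar\phi(s_i)$ tend to zero. The averages of $r(s_i)$ tend to $1/|J|$. It follows that for every $n$
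\[
\|\varphi^*_\Phi\|_1=\int_{J\times F}\Big|\lim_{k\to\infty}\frac1k\sum_{i<k}\phi(s_i,z_i)\Big|\le\frac1n\int_{J\times F}\Big|\sum_{i<n}\big(\phi(s_i,z_i)-\bar\phi(s_i)\big)\Big| .
\]
Let $n<N$ and fix the initial point. If $s_0,\dots,s_{n-1}$ lie in different subintervals, then $z_0,\dots,z_{n-1}$ are independent and uniform. The expected modulus of the last sum is then at most $(\sum_{i<n} r(s_i)^2)^{1/2}$. The other initial points have relative measure at most $n^2/N$. By the Cauchy--Schwarz inequality $\E\|\varphi_\Phi^*\|_1\le C(n^{-1/2}+nN^{-1/2})$. Take $n=\lfloor N^{1/3}\rfloor$.
\end{proof}

\section{Deforming a map with a first integral: preparations for Theorem A}

Let $h$ be given by Theorem B. Fix a smooth function $\beta:\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, such that $\beta'\ge c\min(\beta,1-\beta)>0$ on $(0,1)$.

\subsection{Coordinates on the pieces}

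\begin{lemma}
After shrinking the tube and changing the functions $\rho$, the following holds for some $\eta\in(0,1)$. Each piece is a product $U=\Sigma\times(0,1)$ with coordinates $(x,v)$, where $v=\rho$ and the volume is a constant times $dx\,dv$. Each segment in $U$ has the form $\D\times(0,1)$ with $\D\subset\Sigma$, and $v$ is an affine function of $\sigma$ on it. The segments in $U$ have total volume $\eta\,\vol(U)$.
\end{lemma}

\begin{proof}
Choose a thinner tube, with radius depending on $\sigma$, whose segments in each $U$ have equal volumes adding up to $\eta\,\vol(U)$. Rescale $x$ and reparametrize $\sigma$ so that this tube is $\{|x|\le1\}$, the coordinates extend to $|x|\le 2$, and the volume is $dx\,d\sigma$. Let $\chi(x)$ be a radial cutoff, equal to $1$ near $\D$ and supported in $|x|<2$. We regard it as a function on $U$ that vanishes outside the enlarged segments. On the $l$-th segment let $\zeta=\zeta_l(\rho)$ be the affine function of $\sigma$ that increases from $0$ to $1$ with $\rho$.

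Consider the hypersurface given by $\zeta=\chi v+(1-\chi)\zeta_l(c)$ in the enlarged segments and by $\rho=c$ elsewhere. The volume below it is $\Xi(c)+v\int_U\chi$, where $\Xi(c)=\int_{\{\rho<c\}}(1-\chi)$. With $c=\Xi^{-1}(v\,\Xi(1))$ this volume equals $v\,\vol(U)$. These hypersurfaces are the levels of a new invariant proper submersion $v$.

Take a vector field whose derivative of $v$ is $1$ and which equals $\partial_\zeta$ near the segments. Its divergence has zero mean on every level. We cancel the divergence by adding a field tangent to the levels and supported off the segments. The flow of the sum gives the product structure.
\end{proof}

\subsection{A drift that keeps a first integral}\label{sec.drift}

Choose a ball $\D_0\subset\operatorname{int}\D$ disjoint from $\iota\D_0$. Inside it choose a solid torus
\[
\cO=\{(y,\theta):y\in\R^{d-2},\ |y|\le3d,\ \theta\in\R/\Z\}
\]
whose volume is a constant times $dy\,d\theta$. Take also a standard sphere $\mathsf S\subset\D_0\setminus\cO$ of codimension two that links $\cO$ once. There is a smooth map $\Theta:\D_0\setminus\mathsf S\to\R/\Z$ that equals $\theta$ on $\cO$, equals the polar angle in a tubular neighborhood of $\mathsf S$, and vanishes near $\partial\D_0$. We copy all these objects to $\iota\D_0$ by $\iota$, do the same in every segment, and extend $\Theta$ by zero to the rest of $\Sigma$.

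Let $a_+(y)\in[0,1]$ be smooth, vanish exactly for $|y|\le d$, and equal $1$ for $|y|\ge2d$. Define
\[
a=a_+(y)-c\prod_{i}\beta'(y_i)\ \text{ on the solid tori},\qquad a=1\ \text{ elsewhere},
\]
with $c>0$ determined by $\int_\D(1-a)=|\D|/\eta$. Then $\int_\Sigma a=0$ for every piece, and $a<0$ exactly for $y\in(0,1)^{d-2}$.

Choose a field $Z$ on $\Sigma$ with $\dv Z=a$, invariant under $\iota$ on each $\D$, such that
\[
Z=\Big(\int_0^{y_1}a\,dy_1\Big)\partial_{y_1}\ \text{ on }\cO,\qquad Z\text{ is radial in the normal discs near }\mathsf S .
\]
The radial solution is obtained by integration along rays. The extension to $\Sigma$ exists because $\int_\Sigma a=0$ and the complement of the prescribed regions is connected. The derivative $Z\Theta$ vanishes near $\mathsf S$ and on $\cO$. So it is a smooth $\iota$-invariant function supported in the balls $\D$.

Let $\psi:(0,1)\to(0,\infty)$ satisfy $\psi'>0$ on $(0,\frac13)$, $\psi'=0$ on $[\frac13,\frac23]$ and $\psi'<0$ on $(\frac23,1)$. We take $\psi$ very small, and so flat at both ends that $a\psi(v)\partial_v-\psi'(v)Z$ and $\psi'(v)Z\Theta$ extend smoothly by zero from the pieces to $M$. Put
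\[
Y_0=a\psi\,\partial_v-\psi'Z+(1-a)\,\partial_\theta,\qquad u=1-\psi'\,Z\Theta>0,\qquad Y=Y_0/u .
\]
The term $(1-a)\partial_\theta$ is smooth along the whole tube. We cut it off by a function of $\sigma$ outside $[\sigma_0,\sigma_p]$. There it is tangent to the levels of $v$, and $\Theta=0$.

We have $\dv Y_0=a\psi'-\psi'a=0$. So both $Y$ and $h$ preserve $u\cdot\vol$, which we take as our new volume. Define
\[
h_1=\exp(Y)\circ h,\qquad m=\Theta(x)+\int_{1/2}^v\frac{dv}{\psi}\ \bmod1 .
\]
Since $Y_0m=a-\psi'Z\Theta+(1-a)=u$, we get $Ym=1$. As $h$ preserves $v$ and $\Theta$,
\begin{equation}\label{eq.memory}
m\circ h_1=m\quad\text{almost everywhere.}
\end{equation}

Let $\cN\subset\cO\times(\sigma_0,\sigma_p)$ be the open set of points with $|y|<d$ for which either $y\notin[0,\infty)\times I^{d-3}$ or $v\in(\frac13,\frac23)$. It is disjoint from its mirror image $h(\cN)$. In each segment it contains one \emph{port}
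\[
\{y\in I^{d-2},\ m\in\R/\Z,\ \tfrac13<v<\tfrac23\}.
\]
The complement $\cN_0$ of the ports in $\cN$ is connected, and $Y=\partial_\theta$ on it. On a port, $Y=a\psi\,\partial_v+\partial_m$ in the coordinates $(y,m,v)$. Let $X$ be the field on $\cN$ that is zero on $\cN_0$ and equals $2a\psi\,\partial_v$ in these coordinates on the ports. Then, away from the two ends of each port,
\begin{equation}\label{eq.square}
h_1^2=\exp(X)\quad\text{on }\cN .
\end{equation}

\begin{lemma}\label{lem.sweep}
The $h_1$-orbit of almost every point outside $\cN_0\cup h(\cN_0)$ runs through a port from top to bottom, at every second iterate.
\end{lemma}

\begin{proof}
Take a point of a piece that is recurrent in both directions of time. Follow its trajectory, made of arcs of the flow of $Y$ and of jumps by $h$. The jumps preserve $v$, and also $y$ in the solid tori. Along the flow $\dot v$ has the sign of $a$. For $|y|\le d$ the only coordinate of $y$ that moves is $y_1$, with
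\[
\dot y_1=c\,\psi'(v)\,\beta(y_1)\prod_{i\ge2}\beta'(y_i).
\]
Suppose that $y\in(0,1)^{d-2}$ at some time. In forward time $y$ stays in this cube, and $v$ strictly decreases, as long as $v\ge\frac13$. In backward time $y$ stays in the cube, and $v$ strictly increases, as long as $v\le\frac23$. By recurrence the trajectory crosses all of $[\frac13,\frac23]$ inside the cube.

Otherwise $v$ is nondecreasing along the trajectory, hence constant. Then $a=0$ along it, so $|y|\le d$ and $y_1$ is monotone, hence constant too. Up to a null set, such points lie in $\cN_0\cup h(\cN_0)$.
\end{proof}

\subsection{Networks}

From now on we change only $X$ and the volume, in compact subsets of $\cN$ far from the ends of the ports. If the new field $X'$ preserves the new volume, put
\begin{equation}\label{eq.f}
f=h_1\circ\exp(-X)\circ\exp(X'),
\end{equation}
where $\exp(-X)\circ\exp(X')$ is extended by the identity outside $\cN$. Then $f$ is isotopic to $h$, and $f^2=\exp(X')$ wherever \eqref{eq.square} held. Moreover $f$ preserves a volume on $M$: it is enough to push the change of volume forward by $f$ to the mirror image of $\cN$. We specify $X'$ by its \emph{flux form}, the closed $(d-1)$-form $i_{X'}\vol$.

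A \emph{block} is an orientation preserving embedding of $I^{d-1}\times I$ in $\cN$, with coordinates $(x,t)$, together with a map $\pi$ onto a box $\prod_i[0,l_i]\subset\R^{d-1}$. Its flux form is the pull-back of the standard volume form by $\pi$, with the sign that makes $t$ increase. We use two kinds of blocks.
\begin{itemize}
\item A \emph{wire} has $\pi_i=l_i\beta(x_i)$ for all $i$.
\item A \emph{junction} with parameter $p\in[0,1]$ has the same form, except for one index $i$, where
\[
\pi_i/l_i=\gamma_t(x_i)=(1-\beta(t))\,\beta(x_i)+\beta(t)\big(p\,\beta(3x_i)+(1-p)\,\beta(3x_i-2)\big).
\]
\end{itemize}
These flux forms are flat on the lateral boundary, so they extend by zero across it. The flow lines are the levels of $\pi$. At $t=1$ a junction continues as two wires, attached to the faces $x_i\le\frac13$ and $x_i\ge\frac23$. It cuts the box in the proportion $p:1-p$. Read backwards, it merges two boxes. The flux form of a wire depends only on $\prod l_i$, so a wire can identify any two boxes of equal volume by a diagonal affine map.

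A \emph{network} is a finite union of blocks, joined smoothly along their end faces. It has any prescribed combinatorics, and it can be placed along a graph in any connected open set, whose complement then stays connected. So every volume preserving bijection of boxes that is diagonal affine, with positive entries, on each box of a finite grid and has a grid of images is the holonomy of a network. For fixed embeddings and fixed proportions $p$, the flux form is proportional to the total flux. The flux form of each block has $C^r$ norm at most $C_r\prod l_i$, uniformly in $p$.

\begin{lemma}\label{lem.delay}
Let $\tau(q)$ be the time that the flow line $\{\pi=q\}$ spends in a block. Let $\delta\le1$ be at most the distance from $q$ to the boundary of the box and to the cut. Then $|\nabla\tau(q)|\le C\delta^{-C}$. Here $C$ depends only on the embedding, the volume and an upper bound for the $l_i$.
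\end{lemma}

\begin{proof}
If the volume is $\varrho\,dx\,dt$, then $\tau=\int_0^1\varrho\big/\prod_i\partial_{x_i}\pi_i\;dt$ along the line. So it is enough to show that $\gamma_t'\ge c\dist(\gamma_t,\{0,p,1\})$ for an absolute $c>0$. Write $\lambda=\beta(t)$. On $[\frac13,\frac23]$ we have $\gamma_t'\ge c(1-\lambda)\ge c|\gamma_t-p|$. Let $x\le\frac13$. If $\beta(3x)\le\frac12$, then $\gamma_t'\ge c\gamma_t$. Otherwise $\gamma_t'\ge c\big(1-\lambda+\lambda p(1-\beta(3x))\big)\ge c|\gamma_t-p|$. The case $x\ge\frac23$ is symmetric.
\end{proof}

\subsection{The return map}\label{sec.return}

The flux form of a port is a constant times $dm\wedge d\beta(y_1)\wedge\dots\wedge d\beta(y_{d-2})$. In the middle of the port replace $m\in[0,1]$ in this formula by
\[
s=(1-\chi(v))\,m+\chi(v)\,\beta(3m-1),
\]
where the cutoff $\chi$ equals $1$ on a short interval. Over this interval the port has become a wire, and we remove the middle of that wire. The coordinate $s$ is constant along flow lines, and equals $m$ at the top and at the bottom of the port.

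Multiply the volume by a constant so that the total flux of the ports is one. Merge all the incoming wires side by side in the direction $y_1$, which gives a single wire with box $I\times I^{d-2}$ and coordinates $(s,y)$. Continue it through the following, in this order.
\begin{enumerate}
\item A wire on part of which we make the volume a large constant times $dx\,dt$. Let $\Omega$ be the set swept there by a cross section $\{t=\mathrm{const}\}$ during the time $\vartheta\in(0,1)$. The coordinates $(s,z)$, $z=(y,\vartheta)$, identify it with the open unit cube with Lebesgue measure.
\item A network with $s$-preserving holonomy, which we call the \emph{variable part}.
\item A network that cuts the box into $K$ slices in $s$ and stacks them in $y_1$, so that $s$ becomes $Bs$.
\end{enumerate}
Finally split the box in the direction $y_1$ and connect it to the outgoing wires of the ports.

Let $f$ be given by \eqref{eq.f}. By \eqref{eq.memory}, an orbit that leaves a port arrives at the next one with the same value of $s$. So the first return map of $f$ to $\Omega$ covers $B$. By the choice of $\beta$, every derivative of the chart of $\Omega$ and of its inverse is bounded by a negative power of $\dist(\cdot,\partial\Omega)$. Together with Kac's formula, this shows that the return map is a skew product. It has the form $RH$, where
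\begin{equation}\label{eq.H}
H(s,y,\vartheta)=(s,\,P_s(y),\,\vartheta-\tau(s,y)\bmod1).
\end{equation}
Here $P_s$ is the holonomy and $\tau$ the transit time of the variable part. The skew product $R$ does not depend on the variable part.

The same bounds on the chart, and the factors $2^{-k^2}$, show that $G_\omega$ extends by the identity to a $C^\infty$ conservative diffeomorphism of $M$, isotopic to the identity. Let $\Gamma$ be a smooth fibered map, isotopic to the identity with compact support in $\Omega$. Then the diffeomorphism $f\circ\Gamma\circ G_\omega$ has return map
\begin{equation}\label{eq.Phi}
\Phi=R\,H\,\Gamma\,G_\omega .
\end{equation}
By Lemma \ref{lem.sweep}, the orbit of almost every point meets $\Omega$, except for the points in the part of $\cN$ without flux and in its image.

\section{Proof of Theorem A}

\subsection{Loops}

For positive integers $a,b$ with $a+b\le d-2$ there is a baker's map of $I^{d-2}$ with $2^{ab}$ branches. It multiplies $a$ coordinates by $2^b$, multiplies $b$ other coordinates by $2^{-a}$, and keeps the rest. Let $P_1,\dots,P_{d-2}$ be these maps for the pairs $(1,1),\dots,(d-3,1)$ and $(1,2)$. Put
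\[
w_i=\kappa(\diag(DP_i,1)).
\]
The $w_i$ form a basis of $\R^{d-2}$. Indeed, the vectors of gaps between consecutive logarithms of singular values are, in units of $\log2$, equal to $e_a+ae_{d-2}$ for $1\le a\le d-3$, and $2e_1+e_{d-3}$. Their span contains $(d-1)e_{d-2}$, and hence every $e_a$. Let $\mathcal C$ be the open cone of combinations of the $w_i$ with positive coefficients.

A \emph{loop} of type $i$, with parameters $\varepsilon>0$ and $q\in\mathbb N$, is the following network. An incoming box $[0,\varepsilon]\times I^{d-2}$ is merged with the box $[\varepsilon,q\varepsilon]\times I^{d-2}$. The union passes through a network with holonomy $\id\times P_i$. Then the top slice of width $\varepsilon$ is split off and leaves, while the rest is translated by $\varepsilon$ and led back to the first junction.

Each flow line goes around $q$ times, so the holonomy of the loop is $\id\times P_i^q$. The embedded blocks can be chosen independently of $\varepsilon$ and $q$. The flux form then has $C^r$ norm at most $C_rq\varepsilon$.

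\subsection{The initial map}

Note that $\xi_1>0$. For $K\geq d$ large put
\[
V=\frac{\log K}{\xi_1},\qquad\Lambda^*_j=V(\xi_2+\dots+\xi_{j+1}),\quad 0\le j\le d-1,
\]
and $\Lambda^*=(\Lambda^*_j)_{j=1}^{d-2}$. Then $\Lambda^*_{d-1}=-\log K$. Our aim is to reach $\Lambda(\Phi)=\Lambda^*$ on a manifold of total volume $V$.

A \emph{socket} is a junction that cuts in the direction $s$ with parameter $p=0$, followed by a wire and by the reverse junction. Its two first branches carry no flux, and nothing is attached to them. For the initial variable part, split off the slice $J_1\times I^{d-2}$, pass it through a socket, and merge it back.

So far the total volume does not depend on $K$. We raise it to $V$ by increasing the density in a ball without flux. Next, for every $n\ge1$ we reserve the blocks of $d-2$ loops, one of each type. They carry no flux for the moment, and for different $n$ they lie in disjoint balls that converge to a point. The \emph{free region} is what remains of $\cN$ after removing this point, the support of the flux form and the reserved blocks. It is open and connected.

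\begin{lemma}\label{lem.initial}
For $K$ large one can choose $\Gamma$ so that the map \eqref{eq.Phi} satisfies $\Lambda^*-\Lambda(\Phi)\in\mathcal C$ with positive probability.
\end{lemma}

\begin{proof}
Suppose that $b(RH\Gamma,I)$ is within distance one of $\Lambda^*-c\sum w_i$. By \eqref{eq.kappa} and Theorem \ref{teo.noise} with $S=I$, the vector $\Lambda^*-\Lambda(\Phi)$ is then within $C(d)$ of $c\sum w_i$ with probability at least $\frac12$. This proves the lemma if $c=c(d)$ is large.

It remains to find $\Gamma$. Since $\xi_2>\dots>\xi_d$, for $K$ large there is a positive diagonal matrix $\Delta_*$ with determinant $1/K$ and $\kappa(\Delta_*)=\Lambda^*-c\sum w_i$. At a point near which $RH$ is smooth, write $A=D_z(RH)=O_1\Delta O_2$, with $O_1,O_2$ orthogonal and $\Delta$ positive diagonal. Let $\Pi=\exp(\mathsf a)$ be a signed cyclic permutation matrix of determinant one, with $\mathsf a$ skew-symmetric. Put $E=O_2^{-1}\Delta^{-1}\Delta_*\Pi\, O_2$. Then $\kappa(AE)=\kappa(\Delta_*)$.

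The matrix $\Delta^{-1}\Delta_*$ has determinant one, so $\Delta^{-1}\Delta_*\Pi$ is diagonally conjugate to $\Pi$. Thus $E=L\Pi L^{-1}$ with $|L|_*\le C(|A|_*+|\Delta_*|_*)$. Consider the twist of the unit ball of $\R^d$ given by
\[
(s,z)\mapsto\big(s,\exp(\chi(|(s,z)|)\,\mathsf a)\,z\big),
\]
where $\chi$ drops from $1$ to $0$ in $[1-\eta,1]$. Conjugate it by $\id\times L$ and rescale. This gives a conservative fibered diffeomorphism supported in an arbitrarily small ellipsoid around our point. Its fiber derivative equals $E$ outside a shell of relative volume at most $d\eta$. In the shell its size $|\cdot|_*$ is at most $C(|A|_*+|\Delta_*|_*+|\log\eta|)$.

By Vitali's theorem, finitely many disjoint such ellipsoids cover all but an arbitrarily small part of $\Omega$, with $A$ as close to constant on each of them as we wish. Let $\Gamma$ be the product of the twists. Since $|A|_*\in L^1$, the vector $b(RH\Gamma,I)$ is as close to $\kappa(\Delta_*)$ as we wish when $\eta$ is small.
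\end{proof}

We now fix $K$ and $\Gamma$. Only the variable part will change.

\subsection{The inductive step}

A \emph{configuration of level $n$} is a variable part with a socket on a slice $J_{\ell_0}\times I^{d-2}$, which uses the first $n$ families of reserved loops and for which the total volume is $V$. It may depend on finitely many random variables, independent of $\omega$. The initial variable part has level $0$.

\begin{proposition}\label{pro.step}
Consider a configuration of level $n-1$ with return map $\Phi$, and let $t\in(0,\infty)^{d-2}$ and $w=\sum t_iw_i$. For all large $\ell$ there is a configuration of level $n$ with a socket on $J_\ell$, whose return map $\Phi_\ell$ equals $\Phi$ outside $J_{\ell_0}\times F$. As $\ell\to\infty$ the following hold.
\begin{enumerate}
\item[(a)] The volume of the free region is at least halved.
\item[(b)] In the $n$-th family of loops the flux form has $C^r$ norm at most $C_{n,r}|t|$, where $C_{n,r}$ depends only on the reserved blocks. All other changes of the flux form and of the volume tend to zero in $C^\infty$.
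\item[(c)] For every $k$, $\Phi_\ell^k\to\Phi^k$ almost everywhere. For every $S$, $\limsup b(\Phi_\ell,S)\le b(\Phi,S)+w$.
\item[(d)] $\Lambda(\Phi_\ell)\to\Lambda(\Phi)+w$ in probability.
\item[(e)] For every bounded $\varphi$ of zero mean, $\|\varphi^*_{\Phi_\ell}\|_1\to0$ in probability.
\end{enumerate}
\end{proposition}

\begin{proof}
First fix a power $N$ of $K$. In the two junctions of the socket change the parameter from $0$ to $K^{\ell_0-\ell}$. The first branches now carry the slice $J_\ell\times I^{d-2}$. Join them by the following network, placed in the free region and in the $n$-th family of loops.

The slice passes through a new socket, and is then cut into $N$ slices of width $\varepsilon=|J_\ell|/N$. For $i\le d-2$, the $i$-th slice passes through the loop of type $i$ with $q_i=\lceil t_i/\varepsilon\rceil$. Next, for every $i\le N$, the $i$-th slice passes through a network with holonomy $y\mapsto y+v_i\bmod\Z^{d-2}$. This takes one cut and one exchange in each coordinate, so the embedded blocks do not depend on $v_i$. The slice then passes through a wire in which we add to the volume form the product of $c_i\,d\beta$ and the flux form, where $\beta$ is taken as a function of the longitudinal coordinate. This adds $c_i$ to the transit time. Finally the slices are merged again.

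We take $v_1,\dots,v_N\in I^{d-2}$ and $c_1,\dots,c_{N-1}\in I$ independent and uniform, and put $c_N=-\sum_{i<N}c_i$. So the total volume is unchanged. By applying a compactly supported diffeomorphism of the free region to the new blocks, we make them fill more than half of it. This gives (a). The embeddings depend only on $N$, and the new blocks outside the loops carry flux at most $|J_\ell|$. This gives (b).

We check the hypotheses of Corollary \ref{cor.add} for the maps $H_\ell$ of \eqref{eq.H}. Outside $J_\ell$ only the transit times in the two old junctions have changed. They converge in $C^1$ near almost every point, and Lemma \ref{lem.delay} gives the uniform integrability.

Over the $i$-th slice of $J_\ell$ the holonomy has derivative $D=(DP_i)^{q_i}$ if $i\le d-2$, and $D=\mathrm{Id}$ otherwise. The partial holonomies along a flow line are diagonal, and each entry lies between $1$ and the corresponding entry of $D$. By the chain rule,
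\[
D_zH_\ell=\begin{pmatrix}D&0\\-\nabla_y\tau&1\end{pmatrix}=\begin{pmatrix}\mathrm{Id}&0\\ \alpha&1\end{pmatrix}\begin{pmatrix}D&0\\0&1\end{pmatrix}\begin{pmatrix}\mathrm{Id}&0\\ \alpha'&1\end{pmatrix},
\]
where $|\alpha|$ and $|\alpha'|$ are bounded by a constant times the sum, over all passages through blocks, of the gradients of the transit times. (The older blocks traversed by the slice contribute further factors to $D_zH_\ell$, on both sides. These have uniformly integrable size $|\cdot|_*$, so by \eqref{eq.kappa} we may ignore them.) There are at most $C/\varepsilon$ passages. Let $\delta$ be the smallest distance to a face or a cut during these passages. Different passages through one block use disjoint parts of its box, so $|\{\delta<\eta\}|\le C\eta$. By Lemma \ref{lem.delay}, \eqref{eq.kappa} and \eqref{eq.log},
\[
\int_{J_\ell\times F}\kappa(D_zH_\ell)=\sum_iq_i\varepsilon\,w_i+O\big(|J_\ell|\log^2|J_\ell|\big)+o(1)\longrightarrow w .
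\]
All these limits are uniform in the new variables $v_i,c_i$. They persist if we let $N=N(\ell)\le K^\ell$ tend to infinity slowly enough. Corollary \ref{cor.add}, applied conditionally on all the variables other than $\omega$, gives (c) and (d).

Modulo integers, any $N-1$ of the pairs $(v_i,c_i)$ are independent and uniform. The part of the new network that depends on them is therefore a map $T$ as in Proposition \ref{pro.erg}. Conditioning on all the other variables gives (e).
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem A]
Start from the initial configuration and apply Proposition \ref{pro.step} repeatedly, with all rational $t$ and all large $\ell$, using new independent variables each time. This gives a countable tree of configurations on one probability space. Let $(\varphi_k)$ be dense among the continuous functions of zero mean on the closed cube.

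Almost surely the following hold at every vertex of the tree. For every rational $t$, the limits (d) and (e) hold along a subsequence of $\ell$, simultaneously for all the $\varphi_k$. Moreover $\inf_S|b(\Phi,S)-\Lambda(\Phi)|=0$, by Theorem \ref{teo.noise}. Fix a sample with these properties that also satisfies the conclusion of Lemma \ref{lem.initial}.

We choose a branch of the tree, with diffeomorphisms $f_n$ and return maps $\Phi_n$. Let $\epsilon_n\to0$ be positive, with $C_{n+1,n}\,\epsilon_n\le2^{-n}$. Suppose that $e_{n-1}=\Lambda^*-\Lambda(\Phi_{n-1})\in\mathcal C$. Choose a rational $t$ such that $e_{n-1}-\sum t_iw_i$ lies in $\mathcal C$ and has norm less than $\epsilon_n$. Then $|t|\le C|e_{n-1}|$. For $\ell$ large in the subsequence we obtain $\Phi_n$ with
\[
e_n\in\mathcal C,\qquad|e_n|<\epsilon_n,\qquad\|(\varphi_k)^*_{\Phi_n}\|_1<1/n\quad(k\le n).
\]
Next choose a set $S_n$ and a time $T_n$ such that the inequalities
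\begin{equation}\label{eq.keep}
b_j(\Phi_n,S_i)<\Lambda_j(\Phi_n)+\frac1i\ \ \text{for all }j,\qquad\Big\|\frac1{T_i}\sum_{l<T_i}\varphi_k\circ\Phi_n^l\Big\|_1<\frac1i\ \ \text{for }k\le i
\end{equation}
hold with $i=n$. By (c) and (d), the inequalities with $i<n$ are inherited from $\Phi_{n-1}$ if $\ell$ was large enough.

By (b) and the choice of $\epsilon_n$, we can also arrange that the flux forms and the volumes converge in $C^\infty$, the latter to a volume of mass $V$. So $f_n$ converges in $C^\infty$ to a conservative diffeomorphism $f$, isotopic to $h$. Its return map $\Phi$ is a skew product that coincides with $\Phi_n$ outside a slice whose width tends to zero. Every reserved loop is eventually used, and the volume of the free region tends to zero. Hence the $f$-orbit of almost every point of $M$ meets $\Omega$.

Let $n\to\infty$ in \eqref{eq.keep}. The second inequality gives $(\varphi_k)^*_\Phi=0$ for all $k$. So $\Phi$ is ergodic, and hence so is $f$. The integrands that define $b(\Phi_n,S_i)$ are bounded below by $-r_{S_i}\log K$. So Fatou's lemma, the first inequality and \eqref{eq.mono} give $\Lambda(\Phi)\le\Lambda^*$.

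For $1\le k\le d-1$ put $L_k^*=\max(\Lambda_k^*,\ \log K+\Lambda_{k-1}^*)=V(\xi_1+\dots+\xi_k)$. For a diffeomorphism $g$ with an invariant volume put
\[
L_k(g)=\inf_n\frac1n\int_M\log\|\wedge^kDg^n\|\,d\vol .
\]
This is the integral of the sum of the $k$ largest exponents of $g$, and that sum is nonnegative. Inducing does not change such integrals, and the chart of $\Omega$ does not change exponents because its derivative is log-integrable. Since $\Phi$ is ergodic,
\[
L_k(f)=\max\big(\Lambda_k(\Phi),\ \log K+\Lambda_{k-1}(\Phi)\big)\le L_k^* .
\]
In the same way, and without ergodicity,
\[
L_k(f_n)\ge\max\big(\Lambda_k(\Phi_n),\ \log K+\Lambda_{k-1}(\Phi_n)\big)\longrightarrow L_k^* .
\]
The functional $L_k$ is upper semicontinuous in the diffeomorphism and the volume, so $L_k(f)\ge L_k^*$. Dividing by $V$ we get $\chi_1(f)+\dots+\chi_k(f)=\xi_1+\dots+\xi_k$ for every $k$.
\end{proof}

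\section{Proof of Theorem B}

We denote by $h$ the given diffeomorphism and all its successive modifications by isotopies.

\subsection{An invariant filtration}

Let $g$ be a good function with critical points of every index. By (C1) and (C2), the functions $g$ and $g\circ h$ lie in the same path component of good functions after suitable births have been performed on each of them. They have the same number of critical points of each index, so the same births are performed on both. Births commute with $h$. Hence, after performing them on $g$, there is a path $g_t$ of good functions from $g$ to $g\circ h$.

The regular levels that separate consecutive indices move by an isotopy along this path. After changing $h$ and the path by an isotopy, we may assume that they do not move. This gives an $h$-invariant decomposition
\[
M=X_-\cup W_2\cup\dots\cup W_{d-2}\cup X_+ .
\]
On the cobordism $W_k$ all the critical points of every $g_t$ have index $k$. On $X_-$ they have indices $0,1$, and on $X_+$ indices $d-1,d$. The separating levels are connected.

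\subsection{Splittings of handlebodies}

A \emph{handlebody} is a manifold obtained from finitely many balls by attaching $1$-handles. Corners are rounded when necessary.

\begin{definition}
A \emph{splitting} of a $d$-dimensional handlebody $X$ is a diffeomorphism $X'\times[-1,1]\to X$, where $X'$ is a handlebody of dimension $d-1$. It is considered up to isotopy and up to diffeomorphisms of $X'$.
\end{definition}

A diffeomorphism of $X$ that preserves a splitting is isotopic to a product $h'\times\id$.

\begin{lemma}\label{lem.split}
A ball has exactly one splitting. If a $1$-handle is attached to $X$, a splitting of $X$ determines one of the union. This rule is compatible with isotopies of the attaching maps, and for disjointly attached handles it does not depend on their order.
\end{lemma}

\begin{proof}
The first assertion is (C4), because a reflection of $X'$ reverses the orientation. Write the handle as $D^1\times D^{d-2}\times[-1,1]$. Isotope its two attaching maps to products of embeddings $D^{d-2}\to\partial X'$ with the identity. The union is then $(X'\cup(D^1\times D^{d-2}))\times[-1,1]$.

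The space of product embeddings and the space of all embeddings of a disc have the homotopy types of the frame bundles of $\partial X'$ and of $\partial X$. The inclusion is $2$-connected, because $\partial X'\to\partial X$ and $O(d-2)\to O(d-1)$ are. So the isotopy exists and is unique up to homotopy. The choice of the last axis of the handle ranges over a connected sphere, and does not matter. Different attaching discs can be kept disjoint by general position.
\end{proof}

A generic pair formed by $g_t$ and a gradient-like field presents $X_-$ as a ball with successively attached $1$-handles, and so gives a splitting. Along a generic path the attaching maps move by isotopies, and two handles change their order only when they are disjointly attached. So the splitting is constant, and $h$ preserves it. The same holds for $X_+$.

\subsection{The intermediate cobordisms}

Let $W=W_k$. Turning it upside down if necessary, assume that $2\le k\le d/2$. Normalize the functions $g_t$ to have range $[0,1]$ on $W$, and let $\Sigma$ be the bottom boundary.

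For a generic gradient-like field, the attaching spheres of the critical points form a link in $\Sigma$. Call a submanifold $A\subset\Sigma$ \emph{admissible} if it is obtained from a tubular neighborhood of the link by attaching $1$-handles inside $\Sigma$, if it is connected, and if $\pi_1(A)\to\pi_1(\Sigma)$ is onto. Let $P$ be the closure of $\Sigma\setminus A$. The manifold $A$ has a spine of dimension $k-1$, whose codimension is at least three. Hence $\partial A=\partial P$ is connected, $\pi_1(P)=\pi_1(\Sigma)$, and
\begin{equation}\label{eq.pi1}
\pi_1(\partial P)\to\pi_1(P)\ \text{ is onto.}
\end{equation}

The gradient lines through $P$ give an embedding $e:P\times[0,1]\to W$. The closure $X$ of the complement of its image consists of one ball for each critical point and one $1$-handle for each $1$-handle of $A$. It has a splitting by Lemma \ref{lem.split}. We call the pair formed by $e$ and this splitting a \emph{structure}. Structures are considered up to isotopy and up to diffeomorphisms of $P$. To \emph{stabilize} a structure is to add to $A$ a small trivial $1$-handle, and to $X$ the product of this handle with $[0,1]$. This operation is well defined and commutes with diffeomorphisms.

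\begin{lemma}\label{lem.layer}
There is a structure such that, after an isotopy of $h|_W$, we have $h\circ e=e\circ(h_P\times\id)$ for a diffeomorphism $h_P$ of $P$, and $h|_X$ preserves the splitting.
\end{lemma}

\begin{proof}
First, for a fixed function and field, any two admissible sets give structures with a common stabilization. Indeed, after sliding the feet of their handles, both are neighborhoods of the link together with some arcs. We may take all these arcs disjoint. By \eqref{eq.pi1}, an arc added to an admissible set is homotopic to a trivial one, with its ends moving in $\partial P$. In dimension $d-1\ge5$ it is then isotopic to a trivial one. So the admissible set that uses all the arcs is a stabilization of both. By Lemma \ref{lem.split} the splittings agree.

Second, this stable class is constant along a generic path of functions and fields. Between slides everything moves by an isotopy. At a slide, consider a level between the two critical points involved. By (C3), the descending sphere of the upper one and the ascending sphere of the lower one meet there in one point, with independent tangent spaces. Take a thin regular neighborhood of their union. Let $X_0$ be the union of the gradient lines through this neighborhood and of the invariant manifolds of the two points.

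The lateral boundary of $X_0$ consists of lines that cross $W$. So $X_0$ moves by an isotopy during the slide. Just before and just after the slide, our neighborhood is a regular neighborhood of two disjoint spheres joined by a short arc. At those times $X_0$ is the union of the two balls of the critical points and one $1$-handle, so it is a ball. Add to it the balls of the other critical points, and enough $1$-handles to obtain an admissible set. The embeddings $e$ on the two sides of the slide are isotopic. The splittings agree as well, because the ball $X_0$ has only one.

Apply this to the path from $g$ to $g\circ h$, with gradient-like fields at its ends that correspond under $h$. A structure and its pull-back by $h$ then have a common stabilization. The number of stabilizations is the same for both, as the Euler characteristic of $X$ shows. So the stabilized structure is isotopic to its pull-back, and the lemma follows from the isotopy extension theorem.
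\end{proof}

The boundary of $X$ consists of the face $A$, an opposite face $A'$, and the side $e(\partial P\times[0,1])$. We will need that
\begin{equation}\label{eq.faces}
\text{each face carries the fundamental groups of $\partial X$ and of its component of $\partial W$.}
\end{equation}
For $A$ this follows from admissibility, and from the fact that $X$ is $A\times[0,1]$ with handles of index $k\ge2$ attached, while $\pi_1(\partial X)=\pi_1(X)$. The face $A'$ is a deformation retract of the complement in $\partial X$ of the spine of $A$, which has codimension at least three. Finally, the top of $W$ is $P\cup A'$, so \eqref{eq.pi1} and van Kampen's theorem apply.

\begin{proof}[Proof of Theorem B]
\emph{The pieces.} Apply Lemma \ref{lem.layer} to each $W_k$. By uniqueness of collars we may assume that $h$ is a product near all boundaries and faces, and near the side of $X$. Insert a collar between consecutive terms of the filtration. On it let $h$ preserve the levels and run through the boundary values of the isotopies just used. This does not change the isotopy class of $h$.

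Let $\mathcal K$ be the union of the boundaries of the handlebodies $X_\pm$ and $X\subset W_k$, and of the hypersurfaces $e(P\times\{\frac12\})$. Near the side of $X$ we have coordinates in $\partial P\times\R^2$ in which $h$ is the product of a diffeomorphism of $\partial P$ with the identity. The two last coordinates are the height and the collar coordinate of $\partial P$.

The components of $M\setminus\mathcal K$ are the interiors of the handlebodies and the regions between consecutive components of $\mathcal K$. A region of the second kind consists of an inserted collar and of the adjacent halves of the sets $e(P\times[0,1])$. On it $h$ preserves the height. A suitable function of the height and, near the sides, of the collar coordinate is then an invariant proper submersion onto $(0,1)$. Its levels are copies of the connected separating level. These regions are pieces.

In the same way, each handlebody has an invariant function near its boundary whose levels are smooth parallel copies of the boundary. Inside one such level $h$ is isotopic to a product $h'\times\id$. Absorb this isotopy in a collar, preserving its levels. We may take $h'$ to be a product on a collar of $\partial X'$. Let $\phi\ge0$ be a function of that collar coordinate, which equals $1$ on $\partial X'$, vanishes off the collar, and is regular where it is positive. The function $\phi(x')+w^2$ on $X'\times[-1,1]$ is invariant, and we use its sublevel set $\{\phi+w^2\le\frac12\}$ as the rounded model of the handlebody. Its zero set, the \emph{core}, has measure zero. The interior of the handlebody minus the core is a piece. This proves the first property.

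Call \emph{walls} the cores and the smooth hypersurfaces that form $\mathcal K$. Near them $h$ is a product. An isotopy of the walls that is a product on the collars of their boundaries extends as a product to a neighborhood. Cutting off its generating field by a function of $\rho$, we get an isotopy of $M$ that preserves every $\rho$. We use such isotopies, and isotopies along the levels with compact support in a piece.

\emph{The tube.} Take an arc that starts just before the core of $X_-$ and crosses it. It then runs through the filtration, transversally to the levels of $\rho$ and along the product direction near the walls. In each $W_k$ it enters $X$ through one face, crosses the core, and leaves through the other face. It ends just after crossing the core of $X_+$. It passes through every piece.

By the disc theorem we may assume that $h$ acts on a disc around the first crossing by an orthogonal involution $\iota\ne\id$, of the appropriate determinant. Suppose that $h$ has the required form up to the beginning of some segment of the arc. This segment and its image are sections of $\rho$ with the same initial part. The wall where they end carries the fundamental group of the level. This is \eqref{eq.faces} for a face, and it is clear for $\partial X_\pm$ and for a core. So, after an isotopy of that wall, the two sections have the same end point and are homotopic. By general position we make them coincide through an isotopy along the levels that avoids the earlier part of the arc. By uniqueness of tubular neighborhoods, $h$ can then be taken to be $\iota\times\id$ near this segment too. Induction gives the tube.

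\emph{The volume.} Apply Moser's theorem first to the manifolds $\partial P$ and $\partial X'$. Then apply it to the walls, relative to the collars of their boundaries and to the discs where the tube crosses them. After the resulting isotopies $h$ preserves a product volume near the walls. Extend it to a volume on $M$ that equals $dx\,d\sigma$ on a slightly larger tube. This volume and its image by $h$ agree near the walls and near the tube. They give the same mass to each set $\{\rho<c\}$, because that set is invariant. Moser's theorem on the connected levels of $\rho$, with $\rho$ as a parameter, makes $h$ conservative and keeps all the other properties.
\end{proof}

\section*{Appendix A: One repeated exponent}

The proof of Theorem A used only two facts about the list: the entry assigned to the base of the skew product is positive, and the remaining entries are distinct. If $\xi_i>0$ is assigned to the base, one takes $V=\log K/\xi_i$ and defines $\Lambda^*$ by the other entries. The number $\max(\Lambda_k^*,\log K+\Lambda^*_{k-1})$ is still $V$ times the sum of the $k$ largest entries, so the proof is unchanged. A negative entry is handled by passing to the inverse isotopy class. Hence Theorem A holds for every list with zero sum that has no repetitions once one nonzero entry is deleted.

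Higher multiplicities are beyond this method. Its corrections lie in the cone $\mathcal C$, so they can only move the fiber exponents apart.

\end{document}
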